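\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\dE}{\mathsf{E}}
\newcommand{\dN}{\mathsf{N}}
\newcommand{\dW}{\mathsf{W}}
\newcommand{\dS}{\mathsf{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Divergence of viscosity in the HPP lattice gas\\ with non-zero mean velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Green--Kubo viscosity of the deterministic two-dimensional lattice gas of Hardy, Pomeau and de Pazzis is infinite in every homogeneous product equilibrium with non-zero mean velocity. More precisely, the Green--Kubo sum up to time $T$ is at least of order $(T/\log T)^{1/3}$. No noise is added, no dilute limit is taken, and no ergodic hypothesis is made. The proof slices space-time into planes parallel to a face of the light cone. On each of these, the gas is a stationary stochastic six-vertex model, for whose second-class particle we derive a tail bound on the scale $T^{2/3}$. The viscosity is then bounded using a quadratic test function that pairs the initial and final configurations, and for which different planes decouple.
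\end{abstract}

\section{Introduction}

The HPP gas, introduced by Hardy, Pomeau and de Pazzis in \cite{HPP73}, is a deterministic and reversible model of a planar fluid, and the prototype of the lattice gas automata of \cite{Frisch}. Particles move on $\Z^2$ with one of the four velocities
\[c_\dE=(1,0),\qquad c_\dN=(0,1),\qquad c_\dW=(-1,0),\qquad c_\dS=(0,-1).\]
We write $\eta_i(z,t)\in\{0,1\}$ for the number of particles of velocity $c_i$ that arrive at site $z$ at time $t\in\Z$, and set $\eta(z,t)=(\eta_\dE,\eta_\dN,\eta_\dW,\eta_\dS)(z,t)$. If exactly two particles are present at a site and they meet head on, then both turn through a right angle. All other particles keep their velocities. In other words,
\begin{equation}\label{dyn}
\eta_i(z+c_i,t+1)=\Phi_i\left(\eta(z,t)\right),
\end{equation}
where $\Phi$ is the permutation of $\{0,1\}^4$ that exchanges $(1,0,1,0)$ with $(0,1,0,1)$ and fixes everything else. Collisions conserve the mass $\sum_i\eta_i$ and the momentum $\sum_ic_i\eta_i$.

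Randomness enters only through the initial condition. We take the variables $\eta_i(z,0)$ to be independent with means $\rho_i\in(0,1)$, and put
\[\varphi_i:=\frac{\rho_i}{1-\rho_i},\qquad \chi_i:=\rho_i(1-\rho_i),\qquad \bar\eta_i:=\eta_i-\rho_i.\]
This law is invariant for the dynamics when the two colliding states are equally likely, that is, when
\begin{equation}\label{db}
\varphi_\dE\varphi_\dW=\varphi_\dN\varphi_\dS,
\end{equation}
and we then call $\rho=(\rho_i)$ an \emph{equilibrium}. The equilibria form a three-parameter family, in accordance with the three conservation laws. By \eqref{db}, the mean momentum $\sum_ic_i\rho_i$ vanishes only on the curve where all four densities are equal.

Each current of mass or momentum is the sum of a conserved quantity and a multiple of the stress $\eta_\dE-\eta_\dN+\eta_\dW-\eta_\dS$, and so there is just one Green--Kubo coefficient, the viscosity. Subtracting from the stress its mean and its orthogonal projection onto the centred mass and momentum leaves
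\begin{equation}\label{stress}
\sigma:=\lambda\left(\frac{\bar\eta_\dE}{\chi_\dE}-\frac{\bar\eta_\dN}{\chi_\dN}+\frac{\bar\eta_\dW}{\chi_\dW}-\frac{\bar\eta_\dS}{\chi_\dS}\right),\qquad \lambda:=\frac{4}{\sum_i\chi_i^{-1}}.
\end{equation}
(Indeed, $\sum_ia_i\bar\eta_i$ is conserved in collisions precisely when $a_\dE-a_\dN+a_\dW-a_\dS=0$.) The stress autocorrelation function and the Green--Kubo sum up to time $T$ are defined by
\begin{equation}\label{gk}
\Gamma(t):=\sum_{z\in\Z^2}\Cov\left(\sigma(z,t),\sigma(0,0)\right),\qquad
\nu(T):=\frac{\Gamma(0)}{2}+\sum_{t=1}^{T-1}\left(1-\frac tT\right)\Gamma(t).
\end{equation}
Up to normalisation, the viscosity is the limit of $\nu(T)$ as $T\to\infty$.

It has been believed since the discovery of long-time tails by Alder and Wainwright \cite{AW} that such limits are infinite for two-dimensional fluids; see \cite{PR} for the mode-coupling theory behind this prediction, and \cite{HPP76} for a numerical study of the tail in the HPP gas. For lattice gases with stochastic dynamics, divergence was proved by Landim, Ram\'irez and Yau \cite{LRY}. Their resolvent method rests on the symmetric part of a Markov generator, which a deterministic system does not have. Lower bounds for deterministic systems have been obtained by Prosen \cite{Prosen} and Doyon \cite{Doyon} by projecting the current onto quadratic expressions in conserved quantities. These works concern one dimension, and the superdiffusive bounds of \cite{Doyon} assume clustering properties of the dynamics. As far as we know, the divergence of the viscosity has not been proved in any equilibrium of the HPP gas. Our main result establishes it in all the equilibria that are not at rest.

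\begin{thm}\label{main}
Let $\rho$ be an equilibrium with $\sum_ic_i\rho_i\neq0$. There then exists a constant $c>0$ such that, for all sufficiently large $T$,
\[\nu(T)\geq c\left(\frac{T}{\log T}\right)^{1/3}.\]
\end{thm}

It follows that the stress has a non-summable long-time tail, and that the correction to the ballistic spreading of momentum is superdiffusive.

\begin{crl}\label{cor}
Let $\rho$ be an equilibrium with $\sum_ic_i\rho_i\neq0$.\\
(a) We have $\limsup_{t\to\infty}t^{2/3}(\log t)^{1/3}\,\Gamma(t)>0$.\\
(b) Set $J:=\eta_\dE-\eta_\dW$ and $A:=\Var(\eta_\dE+\eta_\dW-\frac12\sigma)$. There exists $c>0$ such that, for all sufficiently large $T$,
\[\sum_{z\in\Z^2}z_1^2\Cov\left(J(z,T),J(0,0)\right)-AT^2\geq c\,T^{4/3}(\log T)^{-1/3}.\]
\end{crl}

\begin{rem}
We do not settle the case of the gas at rest. The model is not Galilean invariant, so that case does not follow from the others, and the coupling constant in Proposition \ref{overlap} vanishes there. Nor do we prove an upper bound for $\nu(T)$. The exponent $\frac13$ is that of the one-dimensional Kardar--Parisi--Zhang class, cf.\ \cite{BS}. It appears here because the HPP gas has additional conservation laws along lines. For an isotropic fluid, only a logarithmic type of divergence is expected.
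\end{rem}

The conservation law that we use is that a collision does not change $\eta_\dE+\eta_\dN$. The particles that move east or north therefore make up a `carrier' on each of the moving lines $z_1+z_2=t+a$, and this carrier is steered by the particles that cross it in the other two directions. We will see that the latter arrive as independent noise, so that each carrier is exactly a stationary version of the stochastic six-vertex model of Gwa and Spohn \cite{GS}. This leads to our second result, which locates the effect of a single extra particle on the front of its light cone. We write
\[\chi:=\chi_\dE+\chi_\dN,\qquad v:=\chi_\dE/\chi.\]

\begin{thm}\label{tail}
Let $\rho$ be an equilibrium with $\rho_\dE\neq\rho_\dN$, and let $i\in\{\dE,\dN\}$. Consider the two trajectories obtained by setting $\eta_i(0,0)$ equal to $0$ and to $1$ in the initial configuration. At each time $t\geq1$, they differ at exactly one site $(X_t,t-X_t)$ of the line $z_1+z_2=t$. Moreover, there are constants $c,C>0$, depending only on $\rho$, such that
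\[\bP\left(|X_t-vt|\geq ut^{2/3}\right)\leq Ce^{-cu^3},\qquad \forall t\geq1,\ u\geq0.\]
\end{thm}

\begin{rem}
In the six-vertex model, $X_t$ is the position of a second-class particle. The closest earlier estimates are those of Landon and Sosoe \cite{LS}. They require one of the turning probabilities at \eqref{pq} below to exceed $\frac12$, which fails for a slowly moving gas, and so we give a complete proof. Like \cite{LS}, it combines an identity of the type found by Rains \cite{Rains}, used as by Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, with a comparison of second-class particles in the manner of Bal\'azs and Sepp\"al\"ainen \cite{BS}. For a related comparison in the six-vertex model, see \cite{DH}.
\end{rem}

Theorem \ref{tail} does not immediately give Theorem \ref{main}. The stress is a sum over all the carriers, and each carrier drives those behind it, so their large fluctuations might cancel. To exclude this, we use a quadratic test function, as in \cite{Prosen,Doyon}, but take one of its factors at time $0$ and the other at time $T$. Resampling the first factor shows that the test function is almost orthogonal to everything ahead of the given carrier. Resampling the second, and running the dynamics backwards, does the same for everything behind it.

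Section \ref{carriersec} sets out the structure of the gas on planes parallel to the light cone. Theorem \ref{tail} is proved in Section \ref{tailsec}, and Theorem \ref{main} and Corollary \ref{cor} in Section \ref{viscsec}. Throughout, $\rho$ is an equilibrium. The constants $c,C$, and those implicit in $O(\cdot)$, depend only on $\rho$ and may change from line to line.

\section{Carrier dynamics on the light cone}\label{carriersec}

The aim of this section is to identify the law of the gas on a plane parallel to a face of the light cone, and to describe how it responds to the change of a single variable.

We call the points $(z,t)\in\Z^2\times\Z$ \emph{vertices}, and attach $\eta_i(z,t)$ to the directed edge with tail $(z-c_i,t-1)$ and head $(z,t)$. By the variables \emph{at} a vertex we mean those on its four incoming edges. According to \eqref{dyn}, their image under $\Phi$ gives the variables on the four outgoing edges. For $a\in\Z$, define the \emph{sheet}
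\[\Pi_a:=\{(z,t):\:z_1+z_2-t=a\}.\]
Edges of type $\dE$ or $\dN$ stay within a sheet, and we call their variables \emph{carrier variables}. Edges of type $\dW$ or $\dS$ lead from $\Pi_{a+2}$ to $\Pi_a$, and we call their variables \emph{driving variables}. Let $\Psi_{w,s}(e,n)$ denote the first two coordinates of $\Phi(e,n,w,s)$. Thus
\begin{equation}\label{psi}
\Psi_{1,0}(1,0)=(0,1),\qquad\Psi_{0,1}(0,1)=(1,0),
\end{equation}
and $\Psi_{w,s}(e,n)=(e,n)$ in all other cases. The following three properties are immediate.

\begin{description}
\item[Reversibility] The map $\Phi$ is its own inverse. In particular, the whole trajectory is a function of the configuration $\eta(\cdot,s)$ at any one time $s$.
\item[Monotonicity] Each $\Psi_{w,s}$ preserves $e+n$, and hence also the coordinatewise order on $\{0,1\}^2$.
\item[Detailed balance] By \eqref{db}, $\Phi$ preserves the product of the Bernoulli laws with means $\rho_i$.
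\end{description}

We write $\bP$ and $\bE$ for the law of the trajectory and the corresponding expectation. They are invariant under translations of space and time. A \emph{local function} is a function of finitely many of the variables $\eta_i(z,t)$. We will often use the fact that $\eta(z,t)$ is determined by the variables $\eta(z',s)$ with $|z'-z|_1\leq|t-s|$.

Our first lemma is a version of Burke's theorem \cite{Burke}. The technique of deriving independence from a local detailed balance equation for a carrier and a configuration is used for box-ball systems in \cite{CS}; see also \cite{Agg} for the six-vertex model. Call a set $U$ of vertices a \emph{past} if it contains every vertex with $t<0$, and contains the tail of an edge whenever it contains the head.

\begin{lmm}\label{burke}
If $U$ is a past, then the variables on the edges from $U$ to its complement are independent, and those of type $i$ have mean $\rho_i$.
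\end{lmm}
\begin{proof}
For $U=\{t<0\}$, this is the definition of $\bP$. If $U$ has finitely many further vertices, add them one at a time in order of non-decreasing $t$. Each addition replaces the four variables at the new vertex by their image under $\Phi$, so the claim is preserved by detailed balance. For general $U$, it is enough to consider finitely many edges. We can then replace $U$ by the smallest past containing their tails, which has finitely many vertices with $t\geq0$.
\end{proof}

The set $\{t<0\}\cup\bigcup_{a>0}\Pi_a$ is a past. Hence the carrier variables on $\Pi_0$ at time $0$ and the driving variables at the vertices of $\Pi_0$ with $t\geq0$ form an independent family. Let us identify $\Pi_0$ with $\Z^2$ by forgetting $t$. We see from \eqref{psi} that a lone particle travelling east turns north with probability $p$, and a lone particle travelling north turns east with probability $q$, where
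\begin{equation}\label{pq}
p:=\rho_\dW(1-\rho_\dS),\qquad q:=\rho_\dS(1-\rho_\dW),\qquad \frac pq=\frac{\varphi_\dN}{\varphi_\dE}.
\end{equation}
This is the stochastic six-vertex model. (That a reversible circuit gives rise to a Markov evolution along its light cone is familiar in one space dimension, see \cite{BKP}.)

The same description applies backwards in time. Indeed, set
\begin{equation}\label{rev}
\check\eta_i(z,t):=\eta_i(c_i-z,1-t)=\Phi_i\left(\eta(-z,-t)\right).
\end{equation}
Then $\check\eta_i(z+c_i,t+1)=\eta_i(-z,-t)=\Phi_i(\check\eta(z,t))$, and $\check\eta(\cdot,0)$ is distributed as $\eta(\cdot,0)$. So $\check\eta$ has law $\bP$. This symmetry sends the vertex $(z,t)$ to $(-z,-t)$, exchanges incoming and outgoing edges, and preserves their types.

We next change a single variable. Let $b=(i,z,s)$, where $i\in\{\dE,\dN\}$ and $(z,s)\in\Pi_0$, and write $\eta_b:=\eta_i(z,s)$. For $k\in\{0,1\}$, let $\eta^{b,k}$ be the trajectory whose configuration at time $s$ is $\eta(\cdot,s)$ with $\eta_b$ replaced by $k$. For a local function $F$, put $\nabla_bF(\eta):=F(\eta^{b,1})-F(\eta^{b,0})$. Since the coordinates of $\eta(\cdot,s)$ are independent,
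\begin{equation}\label{ibp}
\bE\left[\bar\eta_bF\right]=\chi_i\,\bE\left[\nabla_bF\right].
\end{equation}

\begin{lmm}\label{flip}
The trajectories $\eta^{b,0}$ and $\eta^{b,1}$ are related as follows.\\
(a) At times $t\geq s$, they agree at all vertices of the sheets $\Pi_a$ with $a>0$, and have the same driving variables at the vertices of $\Pi_0$.\\
(b) At times $t\leq s$, they agree at all vertices of the sheets $\Pi_a$ with $a<0$.\\
(c) At each time $t\in\Z$, they differ at exactly one vertex of $\Pi_0$. Exactly one carrier variable differs there, and it equals $k$ in $\eta^{b,k}$.
\end{lmm}
\begin{proof}
All the claims hold at $t=s$, and we argue by induction in each direction. The variables listed in (a) at time $t+1$ lie on edges whose tails belong to sheets with $a>0$, which gives (a). The carrier variables of the two trajectories on $\Pi_0$ are therefore updated by the same maps $\Psi_{w,s}$, and (c) for $t\geq s$ follows from monotonicity.

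Going backwards, $\eta(z,t)$ is the image under $\Phi$ of the variables on the edges leaving $(z,t)$. If $(z,t)\in\Pi_a$, then these edges end in $\Pi_a$ or $\Pi_{a-2}$, which gives (b). If $(z,t)\in\Pi_0$ and $t<s$, then the outgoing driving variables agree by (b). By induction, the outgoing carrier variables differ at just one such vertex, and on just one edge. Applying monotonicity again, we obtain (c).
\end{proof}

We call the sequence of differing carrier edges in (c) the \emph{discrepancy path} of $b$. The site of the vertex at which the trajectories differ at time $t$ is denoted by $(X^b_t,t-X^b_t)$.

Finally, we record a sum rule. Write
\[\omega_t(x):=(\bar\eta_\dE+\bar\eta_\dN)\left((x,t-x),t\right)\]
for the centred load of the carrier on $\Pi_0$. By Lemma \ref{flip}(c),
\begin{equation}\label{gradomega}
\nabla_b\,\omega_t(x)=\mathbf{1}_{\{X_t^b=x\}}.
\end{equation}
Multiplying $\varphi_\dE$ and $\varphi_\dN$ by $e^\theta$ preserves \eqref{db}. We mark the resulting equilibrium by a subscript $\theta$, but keep the centring of $\bar\eta_i$ fixed at $\theta=0$.

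\begin{lmm}\label{tilt}
Let $F$ be a local function of the carrier variables on $\Pi_0$ at times $0,\dots,T$. Then
\[\frac{d}{d\theta}\bE_\theta F=\sum_{x\in\Z}\Cov_\theta\left(F,\omega_0(x)\right)=\sum_{y\in\Z}\Cov_\theta\left(F,\omega_T(y)\right).\]
\end{lmm}
\begin{proof}
We can write $F$ as a function of finitely many carrier variables on $\Pi_0$ at time $0$, and finitely many driving variables at vertices of $\Pi_0$ with $t\geq0$. As noted after Lemma \ref{burke}, all the variables of these two kinds are independent. The law of the driving variables does not depend on $\theta$, so differentiating the product measure gives the first equality. The same argument for $\check\eta$, started at time $1-T$, shows that the derivative also equals the second sum.
\end{proof}

\section{Fluctuations of the discrepancy path}\label{tailsec}

This section is devoted to Theorem \ref{tail}. After reflecting in the diagonal if necessary, we can assume that $\rho_\dN>\rho_\dE$. Then $p>q$ by \eqref{pq}, and so
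\[\gamma:=\frac{1-p}{1-q}\in(0,1).\]

We work with the vertex model in the box $\{0,\dots,m-1\}\times\{0,\dots,n-1\}$, where $m,n\geq1$. Each vertex is given driving variables $(w,s)$ with means $(\rho_\dW,\rho_\dS)$, all of these being independent. Given $\{0,1\}$-valued inputs on the $n$ edges entering the left side and the $m$ edges entering the bottom, the maps $\Psi_{w,s}$ determine a configuration on all the edges of the box. The inputs are always independent of the driving variables. Different configurations are coupled by using the same driving variables, so that ordered inputs give ordered configurations.

For a configuration $\xi$, let $H(\xi)$ be the number of particles leaving through the right side minus the number entering through the bottom. By conservation, it is also the number entering through the left side minus the number leaving through the top. We say that $\xi$ has \emph{parameters} $(\alpha,\beta)$ if its inputs are independent, with odds $\varphi_\dE e^\alpha$ on the left and $\varphi_\dN e^\beta$ on the bottom. The next identity is the one taken from \cite{Rains,EJS,LS}.

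\begin{lmm}\label{mgf}
Let $\psi(\alpha):=n\log(1+\varphi_\dE e^\alpha)-m\log(1+\varphi_\dN e^\alpha)$. If $\xi$ has parameters $(\alpha,\beta)$, then
\[\bE\, e^{(\beta-\alpha)H(\xi)}=e^{\psi(\beta)-\psi(\alpha)}.\]
\end{lmm}
\begin{proof}
Use the second expression for $H$. The exponential weight of the left inputs changes the parameters to $(\beta,\beta)$, and produces the factor $((1+\varphi_\dE e^\beta)/(1+\varphi_\dE e^\alpha))^n$. For parameters $(\beta,\beta)$, detailed balance holds at every vertex. So, as in Lemma \ref{burke}, the top outputs are independent with odds $\varphi_\dN e^\beta$. They contribute the factor $((1+\varphi_\dN e^\alpha)/(1+\varphi_\dN e^\beta))^m$.
\end{proof}

To follow several discrepancies at once, we view a configuration as an evolving word of length $m+n$. Initially the word lists the left inputs from top to bottom, and then the bottom inputs from left to right. We process the vertices one at a time, row by row from the bottom, and from left to right within a row. At each step, the horizontal and vertical inputs of the current vertex are consecutive letters, in that order, and they are replaced by its vertical and horizontal outputs, in that order. The pairs $00$ and $11$ are unchanged, $10$ becomes $01$ with probability $1-p$, and $01$ becomes $10$ with probability $1-q$. The final word lists the top outputs, followed by the right outputs.

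Now let $\xi^-\leq\xi\leq\xi^+$ be coupled configurations. The number of positions at which the words of $\xi^-$ and $\xi^+$ differ is the same at every step. We label these positions, in increasing order, by a fixed interval of integers. Let $\Lambda_0$ and $\Lambda_1$ be the sets of labels at which $\xi$ has a particle in the initial and final words, respectively. For a set $\Lambda$ of labels, let $\Sigma(\Lambda)$ be the sum of its elements.

\begin{lmm}\label{labels}
For any given inputs and any set of labels $\Lambda$,
\[\bP\left(\Lambda_1=\Lambda\right)\leq\gamma^{\Sigma(\Lambda)-\Sigma(\Lambda_0)}.\]
\end{lmm}
\begin{proof}
Condition on $\xi^-$ and $\xi^+$. This imposes a separate constraint on the driving variables of each vertex. Call a vertex free if its inputs are $00$ in $\xi^-$ and $11$ in $\xi^+$. The constraint at a free vertex is empty, so the driving variables at free vertices remain independent and keep their original law.

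At a vertex that is not free, the inputs of $\xi$ coincide with those of $\xi^-$ or with those of $\xi^+$. The same is then true of the outputs, and the set of labels occupied by $\xi$ does not change. A free vertex involves two consecutive labels $j,j+1$. If exactly one is occupied, then the particle moves from $j$ to $j+1$ with probability $1-p$, or from $j+1$ to $j$ with probability $1-q$. Every such transition preserves the measure $\Lambda\mapsto\gamma^{\Sigma(\Lambda)-\Sigma(\Lambda_0)}$. Since this measure dominates the point mass at $\Lambda_0$, it also dominates the conditional law of $\Lambda_1$.
\end{proof}

The two lemmas combine to give an exit estimate. Fix one of the two edges entering the corner $(0,0)$, and call it $b$. The configurations obtained by setting the input on $b$ to $0$ and to $1$ differ along a single directed path, which we again call the discrepancy path of $b$.

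\begin{prp}\label{exit}
Suppose that $r:=n\chi_\dE-m\chi_\dN>0$. For parameters $(0,0)$, the probability that the discrepancy path of $b$ leaves the box through the top is at most $C\exp(-cr^3/(m+n)^2)$.
\end{prp}
\begin{proof}
Set $\theta:=r/(m+n)\leq\frac14$ and $R:=r^3/(m+n)^2$. Couple three configurations $\xi^1\leq\xi^2\leq\xi^3$ with respective parameters
\[(-2\theta,-\theta),\qquad(0,-\theta),\qquad(0,0),\]
in such a way that $\xi^1,\xi^2$ have the same bottom inputs and $\xi^2,\xi^3$ have the same left inputs. Then $D:=H(\xi^2)-H(\xi^1)$ is the number of right outputs at which $\xi^1$ and $\xi^2$ differ.

We first show that $D$ is unlikely to be small. Since $\psi''(0)=r$ and $|\psi'''|\leq(m+n)/4$, we have $\psi''\geq r/2$ on $[-2\theta,0]$. By the Cauchy--Schwarz inequality and Lemma \ref{mgf},
\[\bE\, e^{-\theta D/2}\leq\left(\bE\, e^{-\theta H(\xi^2)}\,\bE\, e^{\theta H(\xi^1)}\right)^{1/2}
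=e^{\psi(-\theta)-\frac12\psi(0)-\frac12\psi(-2\theta)}\leq e^{-\theta^2r/4}=e^{-R/4}.\]
Taking $k:=\lceil R/2\rceil$, we deduce that
\begin{equation}\label{Dsmall}
\bP(D\leq2k)\leq e^{\theta k-R/4}\leq Ce^{-R/8}.
\end{equation}

Next, let $\zeta^1\leq\zeta^2\leq\zeta^3$ be obtained from $\xi^1,\xi^2,\xi^3$ by setting the input on $b$ to $0$, and let $\zeta^4$ be obtained from $\xi^3$ by setting it to $1$. The path of interest is the one along which $\zeta^3$ and $\zeta^4$ differ. Removing one input particle removes exactly one output particle, so $\zeta^1$ and $\zeta^2$ differ in at least $D-1$ right outputs.

Label the differences between $\zeta^1$ and $\zeta^4$ so that $b$ initially has label $0$. The labels on the left side other than that of $b$ are then $-K,\dots,-1$, for some $K\geq0$. By our choice of coupling, these are precisely the labels initially occupied by $\zeta^2$. The configuration $\zeta^3$ initially occupies all labels except $0$. Let $L$ be the label that is not occupied by $\zeta^3$ in the final word. Lemma \ref{labels} gives $\bP(L=j)\leq\gamma^{-j}$, and so
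\begin{equation}\label{Lsmall}
\bP(L\leq-k)\leq C\gamma^k.
\end{equation}
Let $\Lambda_1$ be the set of labels occupied by $\zeta^2$ in the final word. A set $\Lambda=\{j_1>\dots>j_K\}$ of labels is determined by the partition $(j_1+1,\dots,j_K+K)$, whose size is $\Sigma(\Lambda)-\Sigma(\{-K,\dots,-1\})$. This size exceeds $k$ if $j_1\geq k$. Hence, by Lemma \ref{labels} and the generating function for partitions,
\begin{equation}\label{Lambdasmall}
\bP\left(\Lambda_1\cap[k,\infty)\neq\emptyset\right)\leq\gamma^{k/2}\prod_{j\geq1}\left(1-\gamma^{j/2}\right)^{-1}\leq C\gamma^{k/2}.
\end{equation}

Suppose that the path leaves through the top, and that neither of the events in \eqref{Lsmall} and \eqref{Lambdasmall} occurs. The right outputs come after the top outputs in the final word. So every right output at which $\zeta^1$ and $\zeta^2$ differ has its label in $(L,k)\subseteq(-k,k)$. It follows that $D\leq2k$, and the result is obtained by adding \eqref{Dsmall}, \eqref{Lsmall} and \eqref{Lambdasmall}.
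\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
The first claim is contained in Lemma \ref{flip}(c). For the second, note that
\[\{t<0\}\cup\bigcup_{a>0}\Pi_a\cup\left\{(z,t)\in\Pi_0:\:z_1<0\text{ or }z_2<0\right\}\]
is a past. By Lemma \ref{burke}, the restriction of the gas to a box in $\Pi_0$ with corner at the origin is therefore the above vertex model with parameters $(0,0)$. By Lemma \ref{flip}(a), the two notions of discrepancy path agree.

Put $d:=ut^{2/3}$. By increasing $C$, we may assume that $u\geq2$, so $d\geq2$. Let $x:=\lfloor vt-d\rfloor$. If $x<0$, then the event $\{X_t\leq vt-d\}$ is empty. Otherwise, take $m:=x+1$ and $n:=t-x$. On this event, the path leaves the box through the top. Moreover, $m+n\leq2t$ and
\[n\chi_\dE-m\chi_\dN=\chi(vt-x)-\chi_\dN\geq\chi(d-1)\geq\chi d/2.\]
Proposition \ref{exit} thus yields $\bP(X_t\leq vt-d)\leq Ce^{-cu^3}$.

For the other tail, observe that $(e,n)\mapsto(1-n,1-e)$ commutes with every $\Psi_{w,s}$. So, if we reflect the vertex model in the diagonal and exchange particles with holes, then we obtain the same model with $(\rho_\dE,\rho_\dN)$ replaced by $(1-\rho_\dN,1-\rho_\dE)$, and with $\rho_\dW,\rho_\dS$ unchanged. The new densities satisfy \eqref{db} and the standing assumption of this section. The transformation replaces $X_t$ by $t-X_t$ and $v$ by $1-v$. Hence the bound just proved gives $\bP(X_t\geq vt+d)\leq Ce^{-cu^3}$.
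\end{proof}

\section{Divergence of viscosity}\label{viscsec}

We now construct the test function described in the introduction, and use it to prove Theorem \ref{main} and Corollary \ref{cor}. If the mean momentum is non-zero, then some two perpendicular directions have different densities. The symmetries of the square lattice preserve the dynamics, and change $\sigma$ at most by a sign. So we may, and will, assume that $\rho_\dN>\rho_\dE$.

For $z\in\Z^2$, let $\tau_zF(\eta):=F(\eta(\cdot+z,\cdot))$. For local functions $F$ and $F'$, define
\[\ip{F}{F'}:=\sum_{z\in\Z^2}\Cov(\tau_zF,F').\]
This is the limit of the covariance per site of sums of translates over large boxes. It is therefore symmetric and non-negative definite, and it is unchanged if either argument is translated in space. From \eqref{gk} and stationarity,
\begin{equation}\label{nuip}
2T\nu(T)=\ip{Y_T}{Y_T},\qquad Y_T:=\sum_{t=0}^{T-1}\sigma(0,t).
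\end{equation}

Let $\ell:=C_0T^{2/3}(\log T)^{1/3}$ and $\varepsilon:=T^{-3}$. Suppose $b$ indexes a carrier variable on $\Pi_0$ at time $s\in\{0,T\}$. We call its discrepancy path \emph{regular} if
\[\left|X^b_t-X^b_s-v(t-s)\right|\leq\ell/2,\qquad\forall t\in\{0,\dots,T\}.\]
We fix the constant $C_0$ so large that, for all large $T$,
\begin{equation}\label{regular}
\bP\left(\text{the path of $b$ is not regular}\right)\leq\varepsilon.
\end{equation}
For $s=0$, this is possible by Theorem \ref{tail} and a union bound over $t$. For $s=T$, we apply the same argument to $\check\eta$; the shifts by $c_i$ in \eqref{rev} alter the displacement by at most one. From now on, $T$ is large enough that \eqref{regular} holds and $1\leq\ell\leq T$.

Let $B:=\{y\in\Z:\:|y-vT|\leq\ell\}$, and define
\[M_x:=\sum_{y\in x+B}\omega_T(y),\qquad G_x:=\omega_0(x)M_x,\qquad G'_y:=\omega_T(y)\sum_{x\in y-B}\omega_0(x).\]
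Our test function is $G:=G_0$. Note that $G_x=\tau_{(x,-x)}G$, and that the families $(G_x)$ and $(G'_y)$ are two ways of grouping the same products $\omega_0(x)\omega_T(y)$, $y-x\in B$. The following lemma is the step that decouples the sheets.

\begin{lmm}\label{decouple}
(a) If $F$ is a local function such that $\nabla_bF=0$ for every carrier variable $b$ on $\Pi_0$ at time $0$, then $|\Cov(F,G_x)|\leq\varepsilon\|F\|_\infty$ for all $x$. If the same is true at time $T$ instead, then $|\Cov(F,G'_y)|\leq\varepsilon\|F\|_\infty$ for all $y$. Moreover, $\bE G_x=\chi+O(\varepsilon)$.\\
(b) If $F$ is a function of the variables at the vertices $(z,t)\in\Pi_0$ with $0\leq t\leq T$ and $|z_1|\leq2T$, then
\[\ip{F}{G}=\sum_{x\in\Z}\Cov(F,G_x)+O\left(T^2\varepsilon\|F\|_\infty\right).\]
\end{lmm}
\begin{proof}
(a) Let $b$ be either of the two variables making up $\omega_0(x)$. By \eqref{gradomega}, $\nabla_bM_x$ takes values in $\{0,1\}$, and equals $1$ when the path of $b$ is regular. Since $\nabla_b(FM_x)=F\nabla_bM_x$, it follows from \eqref{ibp} and \eqref{regular} that
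\[\left|\bE[FG_x]-\chi\bE F\right|\leq\chi\varepsilon\|F\|_\infty.\]
Taking $F=1$ gives the estimate for $\bE G_x$, and the covariance bound follows because $\chi\leq\frac12$. The proof for $G'_y$ is the same, with $b$ now one of the variables making up $\omega_T(y)$.

(b) The function $F_a:=\tau_{(0,a)}F$ depends only on variables at vertices of $\Pi_a$ at times $0,\dots,T$. By translation invariance,
\[\ip{F}{G}=\sum_{a\in\Z}\sum_{x\in\Z}\Cov(F_a,G_x).\]
By the finite speed of propagation, the summand vanishes unless $|a|,|x|\leq CT$. For $a>0$, Lemma \ref{flip}(a) allows us to apply part (a), so each summand is at most $\varepsilon\|F\|_\infty$ in absolute value. For $a<0$, we regroup the finite sum as
\[\sum_{x}\Cov(F_a,G_x)=\sum_{x,y:\:y-x\in B}\Cov\left(F_a,\omega_0(x)\omega_T(y)\right)=\sum_y\Cov(F_a,G'_y).\]
The last sum has $O(T)$ non-zero terms. By Lemma \ref{flip}(b) and part (a), each of them is at most $\varepsilon\|F\|_\infty$ in absolute value.
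\end{proof}

We next show that the overlap of the stress with $G$ does not decay during the time interval $[0,T]$.

\begin{prp}\label{overlap}
Uniformly over $t\in\{0,\dots,T\}$,
\[\ip{\sigma(0,t)}{G}=2\lambda(\rho_\dN-\rho_\dE)+O(T^{-1}).\]
\end{prp}
\begin{proof}
Let $F:=\bar\eta_j((0,t),t)$, which is a spatial translate of $\bar\eta_j(0,t)$ situated on $\Pi_0$. In view of \eqref{stress}, it is enough to prove that
\begin{equation}\label{goal}
\ip{F}{G}=O(T^2\varepsilon)+\begin{cases}\chi_j(1-2\rho_j),&\text{if }j\in\{\dE,\dN\},\\ 0,&\text{if }j\in\{\dW,\dS\}.\end{cases}
\end{equation}
By Lemma \ref{decouple}(b), we can replace the left-hand side by $\sum_x\Cov(F,G_x)$, which has $O(T)$ non-zero terms. If $j\in\{\dW,\dS\}$, then each term is $O(\varepsilon)$ by Lemmas \ref{flip}(a) and \ref{decouple}(a), and we are done.

Suppose that $j\in\{\dE,\dN\}$. Then
\[\sum_x\Cov(F,G_x)=\sum_{x,y:\:y-x\in B}Q(x,y),\qquad Q(x,y):=\bE\left[F\omega_0(x)\omega_T(y)\right].\]
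Unless $|x|,|y|\leq CT$, one of the three centred factors is independent of the other two, and $Q(x,y)=0$. We will compute the sum of $Q$ over all pairs, and then check that the pairs with $y-x\notin B$ are negligible.

The product $\bE_\theta F\,\bE_\theta\omega_0(x)$ is $O(\theta^2)$. So, applying Lemma \ref{tilt} first at time $T$ and then at time $0$, we find that
\begin{equation}\label{sumrule}
\sum_{x,y}Q(x,y)=\sum_x\frac{d}{d\theta}\Cov_\theta\left(F,\omega_0(x)\right)\Big|_{\theta=0}=\frac{d^2}{d\theta^2}\bE_\theta F\Big|_{\theta=0}=\chi_j(1-2\rho_j).
\end{equation}

Now let $y-x\notin B$. Let $b$, of type $i$, be one of the variables in $\omega_0(x)$, and let $b'$, of type $i'$, be one of the variables in $\omega_T(y)$. If the path of $b$ is regular, then $X_T^b\neq y$, and so $\nabla_b(F\bar\eta_{b'})=\bar\eta_{b'}\nabla_bF$. Using \eqref{ibp} at time $0$ and then at time $T$, we obtain
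\[\bE\left[\bar\eta_bF\bar\eta_{b'}\right]=\chi_i\bE\left[\bar\eta_{b'}\nabla_bF\right]+O(\varepsilon)=\chi_i\chi_{i'}\bE\left[\nabla_{b'}(\nabla_bF)\right]+O(\varepsilon).\]
Here $\nabla_bF$ is the indicator that the path of $b$ uses the edge carrying $F$. The edge by which this path leaves a vertex is determined by the edge by which it enters, together with the four variables at that vertex. Hence $\nabla_bF$ is unaffected by any change of the trajectory that preserves the variables at the vertices visited by the path at times $0,\dots,T$. If the paths of $b$ and $b'$ are both regular, then
\[\left|X^b_s-X^{b'}_s\right|\geq|y-x-vT|-\ell>0,\qquad\forall s\in\{0,\dots,T\}.\]
In that case, Lemma \ref{flip}(c) shows that passing from $\eta$ to $\eta^{b',0}$ or $\eta^{b',1}$ is such a change, and therefore $\nabla_{b'}(\nabla_bF)=0$. It follows from \eqref{regular} that $Q(x,y)=O(\varepsilon)$. Since only $O(T^2)$ pairs contribute, \eqref{goal} is now a consequence of \eqref{sumrule}.
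\end{proof}

It remains to bound the norm of the test function.

\begin{prp}\label{norm}
We have $\ip{G}{G}\leq C\ell$.
\end{prp}
\begin{proof}
Since $\|G\|_\infty\leq CT$, Lemma \ref{decouple}(b) gives
\[\ip{G}{G}=\sum_x\Cov(G_0,G_x)+O(1),\]
and the sum has $O(T)$ non-zero terms. The variables at time $T$ are independent, so the term with $x=0$ is at most $4\bE M_0^2=4\chi|B|\leq C\ell$.

Let $x\neq0$. Applying \eqref{ibp} twice at time $0$, we have
\[\bE[G_0G_x]=\sum_{i,i'\in\{\dE,\dN\}}\chi_i\chi_{i'}\,\bE\left[\nabla_b\nabla_{b'}(M_0M_x)\right],\]
where $b$ is the variable of type $i$ in $\omega_0(0)$, and $b'$ is that of type $i'$ in $\omega_0(x)$. Consider the event that the path of $b$ is regular for both values of $\eta_{b'}$, and the path of $b'$ is regular for both values of $\eta_b$. Prescribing the value of one initial variable increases probabilities by at most a constant factor, so this event has probability $1-O(\varepsilon)$. On it, with the other initial variables held fixed, we can write
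\[M_0=\eta_b+f(\eta_{b'}),\qquad M_x=\eta_{b'}+g(\eta_b)\]
for some functions $f$ and $g$. Consequently,
\[\nabla_b\nabla_{b'}(M_0M_x)=1+\left(f(1)-f(0)\right)\left(g(1)-g(0)\right).\]
By \eqref{gradomega}, both differences lie in $\{0,1\}$. The first one is the indicator of $\{X_T^{b'}\in B\}$, which by regularity vanishes if $|x|>2\ell$. Off the event, we use the bound $|M_0M_x|\leq CT^2$. Since $\bE G_0\,\bE G_x=\chi^2+O(\varepsilon)$, we arrive at
\[\Cov(G_0,G_x)\leq\chi^2\mathbf{1}_{\{|x|\leq2\ell\}}+CT^2\varepsilon.\]
Summing over the $O(T)$ relevant values of $x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\rho_\dN>\rho_\dE$, Proposition \ref{overlap} shows that $\ip{Y_T}{G}\geq cT$ for large $T$. By \eqref{nuip}, the Cauchy--Schwarz inequality and Proposition \ref{norm},
\[2T\nu(T)\geq\frac{\ip{Y_T}{G}^2}{\ip{G}{G}}\geq\frac{cT^2}{\ell}.\]
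Recalling that $\ell=C_0T^{2/3}(\log T)^{1/3}$, we obtain the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) If the claim were false, then the positive part of $\Gamma(t)$ would be $o(t^{-2/3}(\log t)^{-1/3})$. Inserting this into \eqref{gk} would give $\nu(T)=o((T/\log T)^{1/3})$, contrary to Theorem \ref{main}.

(b) Conservation of momentum and \eqref{dyn} imply that
\[J(z,T)-J(z,0)=I(z-c_\dE)-I(z),\qquad I(z):=\sum_{t=1}^{T}\left(\eta_\dE(z+c_\dE,t)+\eta_\dW(z,t)\right).\]
Take the covariance of each side of the first identity with its value at the origin, multiply by $z_1^2$, and sum over $z$. On the left, the equal-time terms vanish by independence. On the right, we sum by parts twice. This gives
\[\sum_zz_1^2\Cov\left(J(z,T),J(0,0)\right)=\ip{I(0)}{I(0)}.\]
The function $h:=\bar\eta_\dE+\bar\eta_\dW-\frac12\sigma$ is conserved in collisions, is orthogonal to $\sigma$, and has variance $A$. By conservation, $h(0,t+1)-h(0,t)$ is a sum of terms of the form $\tau_zF-F$, and so is null for $\ip{\cdot}{\cdot}$. Hence $\ip{h(0,s)}{h(0,t)}=A$ and $\ip{h(0,s)}{\sigma(0,t)}=0$ for all $s,t$. Together with \eqref{nuip}, this yields
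\[\ip{I(0)}{I(0)}=AT^2+\tfrac12T\nu(T),\]
and the claim follows from Theorem \ref{main}.
\end{proof}

\end{document}
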